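\documentclass{article}

\usepackage{amsmath,amssymb}

\newcommand{\pa}[1]{\bigskip\noindent{\bf #1.}\ }
\newcommand{\Aa}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\HH}{{\cal H}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\N}{{\cal N}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dimtot}{\operatorname{dimtot}}

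\begin{document}

\title{Character Sheaves and Wave Front Sets\\ in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize Lusztig's character sheaves on a reductive group by their
characteristic varieties, in every characteristic $p$, the bad ones included.
They are the irreducible equivariant perverse sheaves which have a nilpotent
characteristic variety and are tame along one-parameter subgroups. We also show
that character sheaves lift to characteristic zero together with their
characteristic cycles. The same method of specialization proves Kawanaka's
conjecture on wave front sets for reductive groups over ${\mathbb F}_q$, with
no restriction on $p$ or $q$.
\end{abstract}

\section*{Introduction}

This paper extends the microlocal description of character sheaves to positive
characteristic. Over $\mathbb C$, character sheaves are the irreducible
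equivariant perverse sheaves with a nilpotent characteristic variety. This was
conjectured by Laumon and Lusztig, and proved by Mirkovi\'c and Vilonen
\cite{MV} and by Ginzburg \cite{Gi}. Mirkovi\'c \cite{Mi} found a version for
Lie algebras. It is the one part of his theory which he had to confine to
characteristic zero, since characteristic varieties were then not available
for $p>0$.

They have since been constructed by Beilinson \cite{Be}, and characteristic
cycles by Saito \cite{Sa}. Psaromiligkos \cite{Ps} showed that character
sheaves on a group have nilpotent characteristic varieties, and left the
converse open. Zhou \cite{Zh} proved the Lie algebra theorem of \cite{Mi} for
sufficiently large $p$.

\medskip

The first section shows that restriction to a Levi factor preserves nilpotency.
The second contains the main result: {\em for every $p$, an irreducible
equivariant perverse sheaf on a connected reductive group is a character sheaf
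if and only if its characteristic variety is nilpotent and it is tame along
one-parameter subgroups} (2.2). Tameness cannot be omitted, and (2.3) lists all
sheaves which appear without it. In sections 3 and 4 we lift each character
sheaf to the Witt vectors (3.2) and prove that {\em its characteristic cycle is
the reduction modulo $p$ of the characteristic cycle in characteristic zero}
(4.2).

The last section applies specialization to the counterpart of the
characteristic variety for a finite reductive group, Kawanaka's wave front set.
Its existence was conjectured in \cite{Ka}. It was proved by Lusztig \cite{Lu5}
and Achar--Aubert \cite{AA} for large $p$, and by Taylor \cite{Ta} for good
$p$. Geck \cite{Ge} asked how much of Kawanaka's theory survives for bad $p$.
We prove that {\em every irreducible character of a connected reductive group
over any ${\mathbb F}_q$ has a wave front set} (5.2). Here Gelfand--Graev
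representations are attached to the Hesselink strata of the dual nilpotent
cone.

\medskip

The reduction to cuspidal sheaves follows \cite{Lu1,Mi}, and we use the theorem
that cuspidal sheaves with the appropriate equivariance under the center are
character sheaves (1.6.c). Over $\mathbb C$, restriction of sheaves with
nilpotent characteristic variety was studied in \cite{LN}. That the
parametrization of character sheaves does not depend on $p$ is known from
Lusztig's classification. Nearby cycles in mixed characteristic were applied to
character sheaves in \cite{AC} and to automorphic sheaves in \cite{GR}. The
passage from large to small $p$ by identities of rational functions in $q$ was
used in \cite{GM} for unipotent supports, and in \cite{CP} for counting points
of Hesselink strata.

\subsection*{Notation.}

We fix an algebraically closed field $\Bbbk$ of characteristic $p>0$ and a
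prime $\ell\ne p$. The constructible derived category of $\Ql$-sheaves on $X$
is $D(X)$. The constituents of a complex are the irreducible subquotients of
its perverse cohomology sheaves. Tate twists are omitted, and ULA means
universally locally acyclic. A {\em Kummer system} on a torus is a rank one
local system of finite order prime to $p$.

$G$ is a connected reductive group, $B\supseteq T$ are a Borel subgroup and a
maximal torus, and $W$ is the Weyl group. Gothic letters denote Lie algebras.
Equivariance refers to conjugation unless another action is named. We identify
$T^*G$ with $G\times\fg^*$ by left translations. The nilpotent cone
$\N^*\subseteq\fg^*$ consists of the functionals which vanish on the Lie
algebra of some Borel subgroup. A subset of $T^*G$ is {\em nilpotent} if it
lies in $G\times\N^*$.

\section{Restriction and characteristic varieties}

In sections 1 and 2, $P=L\ltimes U$ is a parabolic subgroup, $Z$ is the largest
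central torus of $L$, and $L'=[L,L]$.

\pa{1.1} For smooth $X$ and $\Ff\in D(X)$ let $\Ch(\Ff)\subseteq T^*X$ be the
characteristic variety (singular support). It has the following properties
(\cite{Be}; for $\Ql$-coefficients, theorem 1.5 in \cite{Ba}).

a) It is the smallest closed conic subset $C$ such that any function $f$ on an
open part of $X$ is locally acyclic for $\Ff$ wherever $df\notin C$.

b) A smooth map $X\to Y$ to a smooth variety is ULA for $\Ff$ if no non-zero
covector pulled back from $Y$ lies in $\Ch(\Ff)$.

c) $\Ch(\Ff)$ is the union of the characteristic varieties of the constituents.
Tensoring with a non-zero local system does not change it.

d) $\Ch$ commutes with smooth pull-back. If $\pi:X\to Y$ is proper and $Y$ is
smooth, then each covector in $\Ch(\pi_*\Ff)$ pulls back into $\Ch(\Ff)$ at
some point of the fiber.

\pa{1.2} For an equivariant complex $\Ff$ on $G$ put
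$\Res_P^G\Ff=(P\to L)_!(\Ff|_P)$. The right adjoint $\Ind_P^G$ is, up to a
shift, the pull-back to $G\times_PP$ followed by the direct image under the
proper map $G\times_PP\to G$. Both functors are transitive, and both are exact
for the perverse $t$-structure (\cite{BY}). We call an irreducible equivariant
perverse sheaf {\em cuspidal} if its restrictions vanish for all proper
parabolic subgroups. We impose no condition on its behavior along the center.

\pa{1.3} Let $L_r=\{g\in L,\ \det(1-\Ad g\,|\,\fg/\fl)\ne0\}$. Conjugation
gives an \'etale map $G\times_LL_r\to G$ and an isomorphism
$U\times L_r\to L_rU$. Therefore
\[
(\Res_P^G\Ff)|_{L_r}\cong\Ff|_{L_r}[-2\dim U]. \leqno(*)
\]
Let $\lambda:\Gm\to Z$ be a cocharacter with centralizer $L$, which contracts
$U$. It defines a grading $\fg=\bigoplus\fg_i$. For $g\in L$ the above
determinant at $g\lambda(t)$ is $\prod_{i\ne0}\det(1-t^i\Ad g\,|\,\fg_i)$. So
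$g\lambda(t)\in L_r$ for all but finitely many $t$. In particular every coset
of $Z$ in $L$ meets $L_r$.

We identify $T^*L$ with the fixed points $L\times(\fg^*)^\lambda$ of $\lambda$
in $T^*G$.

\pa{1.4} {\bf Proposition.} $\Ch(\Res_P^G\Ff)\subseteq\Ch(\Ff)\cap T^*L$.

{\it Proof.} Let $f$ be a function on an affine open $V\subseteq L$ whose
differential avoids $\Ch(\Ff)$. By (1.1.a) it suffices to show that the
vanishing cycles $\Phi_{f-c}(\Res_P^G\Ff)$ are zero for all $c\in\Bbbk$.

Let $U_-$ be the radical of the opposite parabolic. Extend $f$ to the open set
$U_-VU\subseteq G$ by $\tilde f(u_-vu)=f(v)$. This function is
$\lambda$-invariant, so $d\tilde f=df$ at the points of $V$. The set where
$d\tilde f\in\Ch(\Ff)$ is closed in $U_-VU$, is $\lambda$-stable, and misses
$V$. Hence it misses $VU$, which $\lambda$ contracts to $V$. So
$\Phi_{\tilde f-c}\Ff$ is zero on $VU$.

On $V$, the functor $\Res_P^G$ is the hyperbolic localization for the action of
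$\lambda$ on $U_-VU$. On equivariant complexes, hyperbolic localization
commutes with the nearby cycles of an invariant function (\cite{Ri}), hence
also with its vanishing cycles. So $\Phi_{f-c}(\Res_P^G\Ff)$ is the direct
image with proper support of $(\Phi_{\tilde f-c}\Ff)|_{VU}=0$.

\pa{1.5} {\bf Corollary.} Restriction and induction preserve the nilpotency of
characteristic varieties.

{\it Proof.} Let $\xi\in\N^*$ be fixed by $\lambda$. The Borel subgroups on
whose Lie algebra $\xi$ vanishes form a non-empty complete $\lambda$-stable
variety. A fixed point of $\lambda$ in it meets $L$ in a Borel subgroup of $L$.
So $\xi$ is nilpotent for $L$, and (1.4) gives the first claim.

For induction use (1.1.d). After conjugation, any
$(g,\xi)\in\Ch(\Ind_P^G\Ff)$ has $g\in P$, and $\xi|_{\fp}$ is the pull-back of
a covector in $\Ch(\Ff)$. If that covector vanishes on the Lie algebra of a
Borel subgroup $B_L\subseteq L$, then $\xi$ vanishes on the Lie algebra of
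$B_LU$.

\pa{1.6} The construction of character sheaves is recalled in (3.3). Until then
we need only the following known facts, all valid for every $p$.

a) $\Res$ and $\Ind$ take character sheaves to sums of character sheaves
(\cite{Lu2}, 4.8 and 6.9).

b) A character sheaf on $L$ is equivariant for the action $g\mapsto z^mg$ of
$Z$, for some $m$ prime to $p$ (\cite{Lu2}, 2.18).

c) A cuspidal sheaf with the property b) is a character sheaf (\cite{Lu2}, 23.1,
completed by \cite{Sh} and by theorem 2 in \cite{Os}).

d) Character sheaves have nilpotent characteristic varieties (\cite{Ps}; see
also (4.3)).

\section{Sheaves with a nilpotent characteristic variety}

\pa{2.1} We call a complex on $\Gm$ {\em tame at $0$} if the inertia group at
$0$ acts on the generic stalks of its cohomology sheaves quasi-unipotently, and
the wild inertia acts trivially. The first requirement is automatic for
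complexes defined over a finite field, by Grothendieck's monodromy theorem. It
is there because Kummer systems have finite order.

We say that $\Aa\in D(G)$ is {\em moderate at} $g\in G$ if for every
cocharacter $\lambda:\Gm\to Z_G(g)$, the pull-back of $\Aa$ under
$t\mapsto g\lambda(t)$ is tame at $0$.

\pa{2.2} {\bf Theorem.} For an irreducible equivariant perverse sheaf $\Aa$ on
$G$ the following are equivalent.

(i) $\Aa$ is a character sheaf.

(ii) $\Ch(\Aa)$ is nilpotent and $\Aa$ is moderate at every point of $G$.

(iii) $\Ch(\Aa)$ is nilpotent and $\Aa$ is moderate at the points of some dense
open subset of its support.

\pa{2.3} {\bf Theorem.} An irreducible equivariant perverse sheaf on $G$ has a
nilpotent characteristic variety if and only if it is a constituent of some
\[
\Ind_P^G(\Cc\otimes d^*\Ee).
\]
Here $\Cc$ is a cuspidal character sheaf on $L$, the map $d:L\to L/L'$ is the
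projection, and $\Ee$ is any local system on the torus $L/L'$.

\pa{2.4} {\bf Remarks.} a) A tameness condition is needed even for semisimple
$G$. The pull-back of the Artin--Schreier sheaf under the trace on $SL_2$ is an
equivariant local system, and it is not moderate at $1$.

b) In characteristic zero one deduces from a bound on $\Ch(\Aa)$ that $\Aa$ is
locally constant along certain orbits or strata. Both deductions fail for
$p>0$. The constant sheaf on the curve $y=t^p$ has a characteristic variety
orthogonal to $\partial/\partial t$, but it is not locally constant in that
direction. Now consider the direct image of $\Ql$ under the finite map
$(t,u)\mapsto(t,y)$, $y=tu^p+u^{p+1}$. Its characteristic variety lies in the
union of the zero section and the conormal bundle of the line $y=0$. Yet its
rank on this line drops at $t=0$. For this reason we use the characteristic
variety in the central directions only after reaching a cuspidal sheaf, where
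the center splits off.

\pa{2.5} {\bf Lemma.} Let $\Ee$ be an irreducible local system on a torus $Z$.
Suppose that $\Ee$ is moderate at the points of a dense open subset. Then $\Ee$
is a Kummer system.

{\it Proof.} Write $Z=\Gm\times Z_1$, with the projection $\pi:Z\to Z_1$. By
Deligne's theorem (\cite{La}), the sum of the Swan conductors of
$\Ee|_{\Gm\times z}$ at $0$ and $\infty$ is a lower semicontinuous function of
$z\in Z_1$. It vanishes on a dense open set, hence everywhere. By the same
theorem the sheaves $R^i\pi_!(\Ee\otimes\Ll^{-1})$ are then local systems, for
any Kummer system $\Ll$ on $\Gm$.

The tame fundamental group of $\Gm$ is procyclic and is generated by the
inertia at $0$. So on a general fiber $\Ee$ has a Kummer quotient $\Ll$. Then
$\Ee_1=R^2\pi_!(\Ee\otimes\Ll^{-1})$ is non-zero. The map
$\Ee\otimes\Ll^{-1}\to\pi^*\Ee_1$ onto the fiberwise coinvariants is
surjective, so by irreducibility $\Ee=\Ll\boxtimes\Ee_1$. Now $\Ee_1$ inherits
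the hypothesis, and we use induction on $\dim Z$.

\pa{2.6} {\bf Lemma.} Let $\B$ be a cuspidal sheaf on $L$ with a nilpotent
characteristic variety, and let $\nu:Z\times L'\to L$ be the multiplication.
Then $\nu^*\B$ is a sum of sheaves $\Ee[\dim Z]\boxtimes\Cc$. Here $\Ee$ is an
irreducible local system on $Z$, and $\Cc$ is a cuspidal sheaf on $L'$ whose
support is the closure of one conjugacy class. For each such summand, $\B$ is a
summand of $\nu_*(\Ee[\dim Z]\boxtimes\Cc)$.

{\it Proof.} The isogeny $\nu$ is a finite Galois covering up to a universal
homeomorphism. So $\nu^*$ and $\nu_*$ preserve semisimple perverse sheaves, and
the last claim follows by adjunction. Both functors commute with restriction,
so the summands of $\nu^*\B$ are cuspidal.

Let $g\in L$ have semisimple part $s$. If $Z_L(s)^\circ$ lies in a proper Levi
subgroup of $L$, then $g$ lies in the regular part of that subgroup, and $(*)$
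shows that $\B$ has zero stalk at $g$. The remaining elements form finitely
many conjugacy classes modulo $Z$ (\cite{Lu1}, section 2). So a summand of
$\nu^*\B$ is the intermediate extension of an irreducible $L'$-equivariant
perverse sheaf on $Z\times O$, for one class $O\subseteq L'$. The group $L'$ is
transitive on $O$ and acts trivially on $Z$. Hence this summand is
$\Ee'\boxtimes\Cc$, with $\Ee'$ an irreducible perverse sheaf on $Z$ and $\Cc$
the intermediate extension of a local system on $O$.

It remains to see that $\Ee'$ is lisse. As $\nu$ may be inseparable, we do not
pull back the characteristic variety. The map $d:L\to L/L'$ is smooth on every
maximal torus. So a non-zero covector pulled back by $d$ is never nilpotent,
and $d$ is ULA for $\B$ by (1.1.b). The base change of $d$ along $Z\to L/L'$ is
the projection $Z\times L'\to Z$. This projection is therefore ULA for
$\nu^*\B$ and for its summand $\Ee'\boxtimes\Cc$. Over the open part $O$ of its
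support $\Cc$ is a non-zero local system up to a shift, so $\Ee'$ is lisse.

\pa{2.7} {\it Proof of theorem 2.3.} The constituents of the induced sheaves
have nilpotent characteristic varieties by (1.6.d), (1.1.c) and (1.5).

Conversely, let $\Aa$ be irreducible with $\Ch(\Aa)$ nilpotent. Choose $P$
minimal such that $\Mm=\Res_P^G\Aa\ne0$. By exactness and transitivity, all
constituents of the perverse sheaf $\Mm$ are cuspidal. By (1.5), lemma 2.6
applies to all of them. Let $\B$ be an irreducible quotient of $\Mm$. By
adjunction
\[
\Aa\subseteq\Ind_P^G\B .
\]
Take $\Ee$, $\Cc$ and $O$ for $\B$ as in (2.6), and let $e:Z\to L/L'$ be the
restriction of $d$. Since $\Ee$ is a summand of $e^*e_*\Ee$, the projection
formula shows that $\B$ is a summand of
\[
\nu_*(\Ql[\dim Z]\boxtimes\Cc)\otimes d^*e_*\Ee .
\]
The first factor is a sum of cuspidal character sheaves by (1.6.c).

\pa{2.8} {\it Proof of theorem 2.2.} (i) $\Rightarrow$ (ii). Nilpotency is
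(1.6.d). Given $g$ and $\lambda$, let $L$ be the centralizer of $\lambda$. By
(1.3), near $t=0$ the pull-backs of $\Aa$ and $\Res_P^G\Aa$ under
$t\mapsto g\lambda(t)$ agree up to a shift. By (1.6.a,b) the second becomes
constant after a substitution $t\mapsto t^m$ with $m$ prime to $p$.

(ii) $\Rightarrow$ (iii) is obvious.

(iii) $\Rightarrow$ (i). We keep the notation of (2.7). It suffices to show
that $\Ee$ is a Kummer system. Then $\B$ is a character sheaf by (1.6.c), and
so is $\Aa$ by (1.6.a).

Put $S=ZO$ and $S_r=S\cap L_r$, and let $Y$ be the closure of the union of the
conjugates of $S_r$. By (1.3), $S_r$ is dense in $S$, and $Y$ is irreducible of
dimension $\dim G/L+\dim S$. The set $S_rU$ is dense in $\overline SU$ and
consists of conjugates of elements of $S_r$. Therefore
\[
\supp\Aa\subseteq\supp\Ind_P^G\B\subseteq Y .
\]
On the other hand, $(*)$ shows that $\supp\Aa$ contains $L_r\cap\supp\Mm$, which
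contains $S_r$. So $\supp\Aa=Y$.

Every component $S'$ of $\supp\Mm$ is $Z$-stable by (2.6), so it meets $L_r$.
The conjugates of $S'\cap L_r$ fill a subset of $Y$ of dimension
$\dim G/L+\dim S'$. Hence $\dim S'\le\dim S$, and $\overline S$ is itself a
component of $\supp\Mm$. So on some dense open $S_0\subseteq S_r$, the map
$\Mm\to\B$ is a surjection of local systems, up to a shift.

The set of points where $\Aa$ is moderate is invariant under conjugation, and
it contains a dense open subset of $Y$. So we can shrink $S_0$ so that $\Aa$ is
moderate at all of its points. Choose $c\in O$ such that the open set
$Z_0=\{z\in Z,\ zc\in S_0\}$ is not empty. By $(*)$, $\Ee|_{Z_0}$ is a quotient
of a cohomology sheaf of the pull-back of $\Aa$ under $z\mapsto zc$. Every
cocharacter of $Z$ centralizes $zc$. Thus $\Ee$ is moderate at the points of
$Z_0$, and lemma 2.5 applies.

\pa{2.9} In \cite{Ps}, an irreducible perverse sheaf is called {\em tame} if it
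is the intermediate extension of a local system which is trivialized by a
finite \'etale covering, and this covering is tamely ramified over every curve.

\medskip

{\bf Corollary.} A tame irreducible equivariant perverse sheaf with a nilpotent
characteristic variety is a character sheaf. If $p$ does not divide $|W|$,
these are all the character sheaves.

{\it Proof.} Let the local system live on the open part $Y_0$ of the support,
and let $g\in Y_0$. Apart from finitely many points, a curve $g\lambda(t)$ lies
either in $Y_0$ or outside the support. So (2.2.iii) holds.

For the converse, take a character sheaf and a cuspidal character sheaf on a
Levi subgroup $L$ from which it is induced. By sections 3 and 4 of \cite{Lu1},
its generic local system is a summand of the direct image of the cuspidal local
system under a Galois covering, whose group is a subquotient of $W$. By
(1.6.b), the monodromy of the cuspidal local system factors through the
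component group of a stabilizer in $L\times Z$. This group is an extension of a
finite subgroup of $Z(\Bbbk)$ by some $\pi_0Z_L(g)$. If $p\nmid|W|$ then $p$ is
good, and all these groups have order prime to $p$. A Galois covering of degree
prime to $p$ is tame.

\medskip

The assumption on $p$ cannot be dropped, see (4.5). This is why theorem 2.2 is
stated with the condition (2.1).

\section{Character sheaves over the Witt vectors}

From now on $U$ denotes the unipotent radical of $B$.

\pa{3.1} Let $R$ be the ring of Witt vectors of $\Bbbk$, and $K$ an algebraic
closure of its fraction field. We regard $G\supseteq B\supseteq T$ as split
groups over $R$. Kummer systems extend uniquely to $T_R$. On $T_K$ they give
the rank one local systems of order prime to $p$. By character sheaves on $G_K$
we mean those built from these local systems. The sign $\int$ denotes direct
images with proper support.

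\pa{3.2} {\bf Theorem.} Each character sheaf $\Aa$ on $G_\Bbbk$ is the special
fiber of a complex $\Aa_R\in D(G_R)$ which is ULA over $R$, and whose geometric
generic fiber $\Aa_K$ is a character sheaf. The functor of nearby cycles
$\Aa_K\mapsto\Aa$ gives a bijection between the character sheaves on $G_K$ and
on $G_\Bbbk$. It preserves the Ext-groups between them, computed in $D(G_K)$
and $D(G_\Bbbk)$.

\pa{3.3} The construction in section 2 of \cite{Lu2} makes sense over $R$. For
a simple reflection $s$ let $P_s\supset B$ be the corresponding parabolic
subgroup. Let $x_s$ be the root subgroup, $\check\alpha$ the coroot, and
$\dot s$ the standard representative of $s$. For a word $(s_1,\dots,s_n)$ the
multiplication
\[
m:X=P_{s_1}\times_B\cdots\times_BP_{s_n}\to G
\]
is proper. The scheme $X$ is smooth over $R$. The conditions that one of the
factors lies in $B$ define a relative normal crossings divisor. The points of
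its complement $X^\circ$ are uniquely written as
\[
[x_{s_1}(a_1)\dot s_1,\dots,x_{s_n}(a_n)\dot s_n\,tu],\qquad t\in T,\ u\in U .
\]
The other strata are the schemes $X^\circ$ for the subwords.

Pull back a Kummer system $\Ll$ to $X^\circ$ by the coordinate $t$. Extend it
as a local system across the divisors around which it has no monodromy, and
then by zero. Call the result $\overline\Ll$. By Abhyankar's lemma
$\overline\Ll$ is ULA over $R$, and the extension by zero agrees with the full
direct image.

If $s_1\cdots s_n$ fixes $\Ll$, then $\overline\Ll$ is $B$-equivariant and
defines a sheaf on $G\times_BX$. Its direct image under the proper map
\[
\pi:G\times_BX\to G,\qquad(g,x)\mapsto g\,m(x)\,g^{-1},
\]
is $\Gamma(m_!\overline\Ll)$, where $\Gamma=\Gamma_B^G$ is the averaging of
$B$-equivariant complexes over $G/B$. We call the shifts of these direct images
{\em standard}. Standard complexes are ULA over $R$, and Verdier duality
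$\mathbb D$ preserves this class. Their geometric fibers are semisimple by the
decomposition theorem. The constituents of these fibers are, by definition, the
character sheaves.

\pa{3.4} For $w\in W$, pull back a Kummer system $\Ll$ to $BwB=U\dot wTU$ and
extend it by zero to a sheaf $\Delta_w^\Ll$ on $G_R$. Let
$\HH\subseteq D(G_R)$ be the triangulated subcategory generated by these
sheaves. Its objects are equivariant under left and right translations by $U$.
It is closed under tensor products and under $g\mapsto g^{-1}$. For
$\Ff\in\HH$ the complex $\int_G\Ff$ is {\em constant}, by which we mean that
its cohomology sheaves on $\operatorname{Spec}R$ are constant. Indeed, this
holds for affine spaces and for Kummer systems on $\Gm$.

We choose each $\dot w$ to be the product of the $\dot s$ along a reduced word.
We write $a\Ff b$ for the translate of $\Ff$ by $a$ on the left and $b$ on the
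right.

\medskip

{\bf Lemma.} a) If $\Ff\in\HH$, then $\int_{u\in U}u\dot w\Ff$ and
$\int_{u\in U}\Ff\dot w^{-1}u$ lie in $\HH$.

b) $m_!\overline\Ll\in\HH$.

{\it Proof.} Put $I_s\Ff=\int_{a\in{\mathbb A}^1}x_s(a)\dot s\Ff$. By
$U$-equivariance, the first functor in a) is a composition of functors $I_s$, up
to a shift. The second is obtained from it by inversion. In b), the restriction
of $\overline\Ll$ to a stratum is either zero or a rank one local system of
order prime to $p$. The stratum is the product of $T$ and an affine space, so
this local system comes from a Kummer system $\Ll'$. Its direct image is
obtained from $\Delta_1^{\Ll'}$ by applying functors $I_s$. So it suffices to
prove that $I_s\Delta_w^\Ll\in\HH$.

This complex is a direct image under the map ${\mathbb A}^1\times BwB\to G$,
$(a,g)\mapsto x_s(a)\dot sg$. If $sw>w$ the map is an isomorphism onto $BswB$,
and we get a sheaf $\Delta_{sw}^{\Ll}$. If $sw<w$, write $g=x_s(b)\dot sg'$
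with $g'\in BswB$. The locus $b=0$ is a trivial ${\mathbb A}^1$-bundle over
$BswB$, and our sheaf is pulled back from $\Delta_{sw}^\Ll$. Where $b$ is
invertible,
\[
\dot s\,x_s(b)\,\dot s=x_s(-b^{-1})\,\dot s\,\check\alpha(-b)\,x_s(-b^{-1}).
\]
This identifies the map with the projection $\Gm\times BwB\to BwB$, and the
sheaf with the exterior product of a Kummer system and $\Delta_w^\Ll$. Both
loci therefore contribute objects of $\HH$.

\pa{3.5} {\bf Lemma.} If $\Ff,\Ff'\in\HH$ are $B$-equivariant, then
$\int_G\Gamma\Ff\otimes\Gamma\Ff'$ is constant.

{\it Proof.} Cut $G/B$ into Schubert cells. This shows that $\Gamma\Ff$ is a
successive extension of shifts of the complexes
\[
\Ff_w=\int_{u\in U}u\dot w\,\Ff\,\dot w^{-1}u^{-1},\qquad w\in W,
\]
and likewise for $\Ff'$. Since $\Gamma\Ff$ is $G$-equivariant,
$\int_G\Gamma\Ff\otimes\Ff'_w$ is a shift of $\int_G\Gamma\Ff\otimes\Ff'$. So
it suffices to treat $\int_G\Ff_w\otimes\Ff'$.

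Now $\Ff'$ is equivariant under left translations by $U$. So up to a shift we
can replace $\Ff_w$ by its average over these translations. This average is
$\int_{u_1,u_2\in U}u_1\dot w\Ff\dot w^{-1}u_2$, which lies in $\HH$ by
(3.4.a). So does its tensor product with $\Ff'$.

\pa{3.6} {\it Proof of theorem 3.2.} For standard complexes $\B,\B'$ duality
gives
\[
R\Hom_{G_R}(\B,\B')
=R\Hom_{\operatorname{Spec}R}\Big(\int_G\B\otimes{\mathbb D}\B',\ \Ql\Big),
\]
and this is compatible with the same formula on each geometric fiber. The
integral commutes with base change, and it is constant by (3.4.b) and (3.5). So
restriction to either geometric fiber is fully faithful on standard complexes.

Idempotents split in all three derived categories. Hence the categories of
direct summands of sums of standard complexes on $G_R$, $G_K$ and $G_\Bbbk$ are
equivalent. On each fiber the indecomposable objects of this category are the
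shifts of character sheaves. On $G_R$ its objects are ULA over $R$, so the
equivalence from $G_K$ to $G_\Bbbk$ is the functor of nearby cycles. This
functor is $t$-exact, so it matches character sheaves without a shift.

\section{Characteristic cycles}

\pa{4.1} Let $X$ be smooth of dimension $n$ and $\Ff\in D(X)$. Let
$C\supseteq\Ch(\Ff)$ be closed, conic and of pure dimension $n$. By theorem 5.9
in \cite{Sa} there is a unique linear combination $\CC(\Ff)$ of the components
of $C$ which satisfies the Milnor formula
\[
-\dimtot\,\Phi_x(\Ff,f)=(\CC(\Ff),df)_x .
\]
Here $f$ is any function on an \'etale neighborhood of a point $x$ such that
$df$ meets $C$ at most over $x$. The total dimension $\dimtot$ of the vanishing
cycles is the dimension plus the Swan conductor. For perverse $\Ff$ the cycle
is effective and its support is $\Ch(\Ff)$. For $\Ql$-sheaves both sides are
computed on the reduction of any integral form (\cite{UYZ}).

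A cycle on $T^*G_K$ is defined over a finite extension of the fraction field of
$R$. Its {\em specialization} is the special fiber of its closure, counted with
multiplicities (\cite{Fu}, 20.3).

\pa{4.2} {\bf Theorem.} For any character sheaf $\Aa$ on $G_\Bbbk$, the cycle
$\CC(\Aa)$ is the specialization of $\CC(\Aa_K)$. In particular $\Ch(\Aa)$ is
the special fiber of the closure of $\Ch(\Aa_K)$.

\pa{4.3} In the relative cotangent bundle of $G_R$ consider the closed subset
\[
\Lambda=\{(g,\xi)\in G\times\N^*,\ (\Ad^*g)\,\xi=\xi\}.
\]
In every characteristic $G$ has finitely many orbits in $\N^*$ (see \cite{Xu}).
The part of $\Lambda$ over one orbit is a homogeneous bundle whose fiber is the
stabilizer. So both geometric fibers of $\Lambda$ have pure dimension $\dim G$.

\medskip

{\bf Lemma.} Let $V\to G_R$ be \'etale and let $f:V\to{\mathbb A}^1_R$ be a
function whose relative differential avoids $\Lambda$. Then $f$ is ULA for all
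standard complexes, and for their natural integral forms.

{\it Proof.} Let $(h,x)\in G\times_BX$ lie over $g\in G$. The strata of $X$ are
stable under right translation by $B$, and the strata of $G\times_BX$ are
$G$-stable. So $d\pi$ maps the tangent space of the stratum at $(h,x)$ onto a
subspace of $\fg$ which contains $(\Ad h)\fb$ and $(\Ad g^{-1}-1)\fg$. Any
covector which kills this subspace lies in $\Lambda$.

Hence $f\circ\pi$ is smooth on every stratum. This means that our divisor has
normal crossings relative to ${\mathbb A}^1_R$. By Abhyankar's lemma
$\overline\Ll$ is ULA over ${\mathbb A}^1_R$, and this property is preserved by
the proper map $\pi$.

\medskip

The same proof works over $\Bbbk$ and over $K$. So the characteristic varieties
of character sheaves lie in the fibers of $\Lambda$.

\pa{4.4} {\it Proof of theorem 4.2.} We use the following form of the
continuity of the Swan conductor (proposition 2.16 in \cite{Sa}). Let
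$f:V\to{\mathbb A}^1_R$ be of finite type and let $\Ff$ be a constructible
complex on $V$ with coefficients in a finite field. Let $D\subseteq V$ be closed
and finite over $R$, with a single closed point $x$. Suppose that $\Ff$ is
locally acyclic over $R$, and that $f$ is locally acyclic for $\Ff$ outside
$D$. Then
\[
\dimtot\,\Phi_x(\Ff_\Bbbk,f_\Bbbk)
=\sum_{z\in D(K)}\dimtot\,\Phi_z(\Ff_K,f_K). \leqno(**)
\]

To apply this we need a good integral form of $\Aa_R$. The complex $\Aa_R$ is
cut out of a standard complex by an idempotent. A multiple of this idempotent
acts on the integral form of the standard complex. Its image on the appropriate
perverse cohomology sheaf is, up to a shift, an integral form of $\Aa_R$. Over
a regular base, the perverse cohomology sheaves of a ULA complex and all their
subquotients are again ULA (\cite{HS}). We apply this to the bases
$\operatorname{Spec}R$ and ${\mathbb A}^1_R$. So our integral form and its
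reduction are ULA over $R$, and they satisfy lemma 4.3.

The specialization of $\CC(\Aa_K)$ is supported in $\Lambda_\Bbbk$, so it
suffices to check that it satisfies the Milnor formula for $\Aa$. Let $f_\Bbbk$
be a function on an \'etale neighborhood of $x\in G_\Bbbk$, such that
$df_\Bbbk$ meets $\Lambda_\Bbbk$ exactly over $x$. After shrinking, lift the
neighborhood to an \'etale $V\to G_R$ and the function to
$f:V\to{\mathbb A}^1_R$. The closed set $D=(df)^{-1}\Lambda$ is quasi-finite
over $R$ at $x$. Since $R$ is henselian, we can shrink $V$ so that $D$ is
finite over $R$ and $x$ is its only closed point. By $(**)$ and the Milnor
formula over $K$,
\[
-\dimtot\,\Phi_x(\Aa,f_\Bbbk)=\sum_{z\in D(K)}(\CC(\Aa_K),df_K)_z .
\]
Intersection products commute with specialization (\cite{Fu}, 20.3). So the
right hand side is the intersection number at $x$ of $df_\Bbbk$ with the
specialization of $\CC(\Aa_K)$. This proves the first claim. The second follows
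because the cycles are effective.

\pa{4.5} {\bf Example.} Let $G=SL_2$ and let $\Aa$ be the non-constant summand
of the sheaf induced from the constant sheaf on $T$. Its generic monodromy is
that of the double covering $t\mapsto t+t^{-1}$ of the line of traces. Over $K$
the conormal bundles of the regular classes with traces $2$ and $-2$ each occur
once in $\CC(\Aa_K)$. For $p=2$ these classes merge, so theorem 4.2 gives the
multiplicity $2$. Indeed, the covering is then wildly ramified with Swan
conductor $1$. So this character sheaf is not tame in the sense of (2.9).

\section{An application to wave front sets}

In this section $\Bbbk=\overline{\mathbb F}_p$, and $G$ is defined over
${\mathbb F}_q$ with Frobenius map $F$. (So the Suzuki and Ree groups are not
considered.) We take $B$ and $T$ to be $F$-stable. Then $F$ is the composition
of the split Frobenius with a pinned automorphism $\sigma$ of finite order. A
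rational function is called {\em universal} if it has no poles at prime powers,
and if it depends on the root datum, on $\sigma$ and on the combinatorial data
indicated, but not on $p$ or $q$. We fix a rational scalar product on the span
of the roots, invariant under $W$ and $\sigma$.

\pa{5.1} Let $\Oo$ be a $\sigma$-stable nilpotent orbit of the {\em complex}
group with the root datum of $G$. Its weighted Dynkin diagram is a dominant
cocharacter $h$ of $T$. It defines a grading $\fg=\bigoplus\fg_i$ and a Levi
subgroup $L=Z_G(h)$. Let $U_i\subseteq U$ be generated by the root subgroups
with $\langle\alpha,h\rangle\ge i$. Root coordinates identify $U_2/U_3$ with
$\fg_2$. The identification is $L$-equivariant: the action of $L$ on $U_2/U_3$
commutes with the dilations $h(t)$, so it is linear.

The weights of $V=\fg_2^*$ lie on the hyperplane $\langle\,\cdot\,,h\rangle=-2$.
Let $\gamma$ be the point of this hyperplane nearest to the origin. A vector
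$\xi\in V$ is {\em semistable} if for every $l\in L$ the convex hull of the
weights occurring in $l\xi$ contains $\gamma$. Let $V_\Oo\subseteq V$ be the
set of semistable vectors. For $\Oo=0$ we put $V_\Oo=V=0$. These sets describe
the Hesselink strata of $\N^*$, which in every characteristic are indexed by
the complex nilpotent orbits (\cite{CP}).

Fix a non-trivial character $\psi$ of ${\mathbb F}_q$. For $\xi\in V_\Oo^F$ put
\[
\Gamma_\xi=\Ind_{U_2^F}^{G^F}(\psi\circ\xi),\qquad\text{and let}\qquad
\Gamma_\Oo=\sum_{\xi\in V_\Oo^F}\Gamma_\xi .
\]
For good $p$ the set $V_\Oo$ is the open $L$-orbit in $V$. In that case
$\Gamma_\xi$ is $q^{\dim\fg_1/2}$ times Kawanaka's generalized Gelfand--Graev
character.

\pa{5.2} {\bf Theorem.} Let $p$ and $q$ be arbitrary. For each irreducible
character $\rho$ of $G^F$ there is a unique $\sigma$-stable orbit $\Oo_\rho$
such that

(i) $\rho$ occurs in $\Gamma_\xi$ for some $\xi\in V_{\Oo_\rho}^F$;

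(ii) if $\rho$ occurs in $\Gamma_\xi$ with $\xi\in V_\Oo^F$, then $\Oo$ lies in
the closure of $\Oo_\rho$.

\medskip

We will show that $\Gamma_\Oo$ is a combination of Green functions with
universal coefficients. This reduces the theorem to the known case of large $p$.

\pa{5.3} An {\em ideal} is a set $I$ of positive roots which contains every
root of the form $\alpha+\beta$ with $\alpha\in I$ and $\beta>0$. It defines a
normal subgroup $U_I$ of $B$. For $\sigma$-stable $I$ and $g\in G^F$ put
\[
\phi_I(g)=\#\{xB\in(G/B)^F,\ x^{-1}gx\in U_I\}.
\]

{\bf Lemma.} $\Gamma_\Oo=\sum_Ic_{\Oo,I}(q)\,\phi_I$, where $I$ runs over the
$\sigma$-stable ideals and the $c_{\Oo,I}$ are universal.

{\it Proof.} For $\Oo=0$ we get the regular character $|B^F|\phi_\emptyset$, so
let $\Oo\ne0$. For a set $E$ of weights of $V$, let $V(E)$ be the span of the
corresponding weight lines. Consider $\sigma$-stable triples $(M,E,\delta)$.
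Here $M$ is a standard Levi subgroup of $L$, the space $V(E)$ is $M$-stable,
and $\delta$ is a rational weight fixed by the Weyl group of $M$. Define
$V(E)^\delta\subseteq V(E)$ as in (5.1), with $M,\delta$ in place of
$L,\gamma$. We claim that on $V(E)^F$
\[
{\bf 1}_{V(E)^\delta}=\sum_Jc_J(q)\sum_{x\in M^F/(B\cap M)^F}{\bf 1}_{xV(J)},
\leqno(\dagger)
\]
with universal $c_J$. Here $J$ runs over the $\sigma$-stable subsets of $E$
which are closed, within $E$, under adding positive roots of $M$.

We use induction on $|E|$. If $\delta$ is not in the convex hull of $E$, the
left side is zero. Otherwise we use the Hesselink--Kirwan--Ness stratification,
which exists in every characteristic (\cite{Ki}, sections 12 and 13;
\cite{CP}). Let $\beta\ne\delta$ be the point nearest to $\delta$ in the convex
hull of some subset of $E$, and suppose that $\mu=\beta-\delta$ is dominant for
$M$. Then $\mu$ defines a standard parabolic $P_\mu\subseteq M$ with Levi
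factor $M_\mu$. Let $E_0$ and $E_+$ consist of the $\chi\in E$ for which
$(\chi-\beta,\mu)$ is zero, respectively positive. The non-zero vectors outside
$V(E)^\delta$ are then the disjoint union, over these $\beta$, of the bijective
images of
\[
M\times_{P_\mu}\big(V(E_0)^\beta+V(E_+)\big),
\]
where $V(E_0)^\beta$ is taken with respect to $M_\mu$. Some of these sets may be
empty, but the list of the $\beta$ does not depend on $p$.

Only $\sigma$-stable $\beta$ contribute $F$-fixed points. We have $E_0\ne E$,
since $(\delta-\beta,\mu)<0$. So $(\dagger)$ holds for $(M_\mu,E_0,\beta)$.
Replace each $J$ in it by $J\cup E_+$ and sum over $M^F/P_\mu^F$. This
expresses the characteristic function of the stratum in the required form. The
characteristic functions of $V(E)$ and of $0$ also have this form, with the
coefficient $|M^F/(B\cap M)^F|^{-1}$. This proves $(\dagger)$.

Now take the Fourier transform of $(\dagger)$ for $V_\Oo$. It turns
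${\bf 1}_{V(J)}$ into $q^{|J|}$ times the characteristic function of
$V(J)^\perp\subseteq U_2/U_3$. The preimage of $V(J)^\perp$ in $U_2$ is $U_I$
for a $\sigma$-stable ideal $I$. Finally, the function on $G^F$ induced from
${\bf 1}_{U_I}$ on $U_2^F$ is $|B^F/U_2^F|\,\phi_I$, and the same holds for its
$L^F$-conjugates.

\pa{5.4} For $w\in W$ let $T_w$ be the corresponding $F$-stable maximal torus,
and let $R_w(\theta)$ be the Deligne--Lusztig character for a character
$\theta$ of $T_w^F$. The Green function $Q_w$ is its restriction to the
unipotent elements, extended by zero. It equals
$|T_w^F|^{-1}\sum_\theta R_w(\theta)$ (\cite{DL}).

Let $\G$ be the direct image of $\Ql$ under $G\times_BB\to G$, with its
$W$-action. For unipotent $u$, the value $Q_w(u)$ is the trace of the Frobenius
twisted by $w$ on the stalk $\G_u$. This holds for all $p$ and $q$ (\cite{Lu4},
and theorem 5.5 in part II of \cite{Sh}).

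\medskip

{\bf Lemma.} Let $I$ be a $\sigma$-stable ideal.

a) $\phi_I$ is a linear combination of Green functions.

b) $\sum_{u\in U_I^F}Q_w(u)$ is the value at $q$ of a universal polynomial.

{\it Proof.} a) Over $R$, let $\Ss_I$ be the direct image of $\Ql$ under the
proper map $G\times_BU_I\to G$. It is ULA over $R$ since the source is smooth.
When $I$ consists of all positive roots, this is the Springer sheaf $\Ss$.

In characteristic zero the exponential map identifies $\Ss_I$ with its analogue
on the Lie algebra. By a theorem of Precup and Sommers (\cite{PS}), that
analogue is a sum of shifts of summands of the Springer sheaf. Nearby cycles
take $(\Ss_I)_K$ to $(\Ss_I)_\Bbbk$ and $\Ss_K$ to $\Ss_\Bbbk$. So
$(\Ss_I)_\Bbbk$ is a sum of shifts of summands of $\Ss_\Bbbk$.

Up to a shift, $\Ss_\Bbbk$ is a semisimple perverse sheaf with endomorphism
algebra $\Ql[W]$ (\cite{Lu1}). So the trace functions of its $F$-stable
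irreducible summands are combinations of the $Q_w$. Hence so is the trace
function $\phi_I$ of $(\Ss_I)_\Bbbk$.

b) Work over the integral closure $\overline R$ of $R$ in $K$. By local
acyclicity $\G$ is the full direct image of $\G_K$, so the action of $W$ on
$\G_K$ extends to $\G$. On the special fiber this is the usual action, because
it is so over the regular semisimple elements.

The complex $\int_{U_I}\G$ is the compactly supported cohomology of the scheme
of pairs $(u,xB)$ with $u\in U_I\cap xBx^{-1}$. Over each Schubert cell this
scheme is an affine space. So $\int_{U_I}\G$ is constant and lives in even
degrees. On the special fiber, the split Frobenius has the single eigenvalue
$q^i$ in degree $2i$. By constancy, the graded representation of
$W\rtimes\langle\sigma\rangle$ on this cohomology is the one found in
characteristic zero. Now use the trace formula.

\pa{5.5} {\bf Proposition.} For an irreducible character $\rho$ of $G^F$ put
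$m_w(\rho)=\sum_\theta\langle R_w(\theta),\rho\rangle$. There are universal
rational functions $b_{\Oo,w}$ such that
\[
\langle\Gamma_\Oo,\rho\rangle=\sum_{w\in W}b_{\Oo,w}(q)\,m_w(\rho).
\]

{\it Proof.} By the orthogonality relations of \cite{DL}, any linear
combination $\phi$ of Deligne--Lusztig characters equals
$|W|^{-1}\sum_{w,\theta}\langle\phi,R_w(\theta)\rangle R_w(\theta)$. By (5.4.a)
this applies to $\phi_I$. Since
$\langle\phi_I,R_w(\theta)\rangle=|B^F|^{-1}\sum_{u\in U_I^F}Q_w(u)$, we get
\[
\langle\phi_I,\rho\rangle
=\frac1{|W|\,|B^F|}\sum_{w\in W}m_w(\rho)\sum_{u\in U_I^F}Q_w(u).
\]
It remains to use (5.4.b) and (5.3).

\pa{5.6} {\it Proof of theorem 5.2.} Uniqueness is clear. For existence, embed
$G$ into $\tilde G=(G\times T)/Z(G)$, where $Z(G)$ is the scheme-theoretic
center. The center of $\tilde G$ is a torus. The character $\Gamma_\Oo$ of
$G^F$ is $\tilde G^F$-invariant, and it induces to the character $\Gamma_\Oo$
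of $\tilde G^F$. Let $\tilde\rho$ be an irreducible character of $\tilde G^F$
above $\rho$. By Clifford theory, $\rho$ occurs in the first $\Gamma_\Oo$ if
and only if $\tilde\rho$ occurs in the second. So we can assume that the center
of $G$ is a torus. The groups with this root datum then have connected center
in every characteristic.

We use two known results for such groups.

\medskip

(A) (\cite{Lu3}, theorem 4.23; valid for all $q$.) The irreducible characters
are divided into series. These are indexed by the $q\sigma$-stable $W$-orbits
of elements $s\in X^*(T)\otimes{\mathbb Q}/{\mathbb Z}$ of order prime to $p$.
The parametrization of the series of $s$, and the multiplicities of its members
in the Deligne--Lusztig characters, depend only on the root datum, on $\sigma$,
and on the action of $q\sigma$ on $Ws$.

(B) (\cite{Lu5}, theorem 11.2, and \cite{AA}; see also \cite{GM}, and sections
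14 and 15 of \cite{Ta}.) If $p$ is large then theorem 5.2 holds. Moreover, for
$\xi\in V_{\Oo_\rho}^F$ the integers
$q^{-\dim\fg_1/2}\langle\Gamma_\xi,\rho\rangle$ are bounded in terms of the
root datum.

\medskip

Let $\rho$ lie in the series of $s$, and let $N$ be the order of $s$. By
Dirichlet's theorem there are infinitely many primes $q'\equiv q\pmod N$. For
each large such $q'$ consider the group over ${\mathbb F}_{q'}$ with the same
root datum and the same $\sigma$. By (A) it has an irreducible character
$\rho'$ with $m_w(\rho')=m_w(\rho)$ for all $w$. Passing to an infinite set of
primes $q'$, we can assume that $\Oo_{\rho'}$ is one and the same orbit. We call
it $\Oo_\rho$. Put $M_\Oo=\sum_wm_w(\rho)\,b_{\Oo,w}$. By (5.5),
\[
M_\Oo(q)=\langle\Gamma_\Oo,\rho\rangle,\qquad
M_\Oo(q')=\langle\Gamma_\Oo,\rho'\rangle .
\]

If $\Oo$ is not in the closure of $\Oo_\rho$, then $M_\Oo$ has infinitely many
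zeros by (B). So $M_\Oo=0$ and $\rho$ does not occur in $\Gamma_\Oo$. Each
$\Gamma_\xi$ is an actual character, so this proves (ii).

Now let $\Oo=\Oo_\rho$. We have to show that the non-zero function $M_\Oo$ does
not vanish at the given $q$. Over ${\mathbb F}_{q'}$, group the vectors $\xi$
into $L^F$-orbits. This gives
\[
M_\Oo(q')=q'^{\,\dim\fg_1/2}\sum_\xi n_\xi\,\frac{|L^F|}{|L_\xi^F|}.
\]
Since $V_\Oo$ is a single $L$-orbit for large $q'$, the number of terms is at
most $|\pi_0L_\xi|$, which is bounded. By (B) the integers $n_\xi\ge0$ are
bounded and not all zero. Each of the orders $|L^F|$ and $|L_\xi^F|$ is a
bounded positive integer, times a power of $q'$, times a product of cyclotomic
polynomials in $q'$, and its total degree is at most $\dim G$.

So the right side is the value at $q'$ of one of finitely many rational
functions, each of which is positive on $(1,\infty)$. One of them agrees with
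$M_\Oo$ at infinitely many points, and therefore equals $M_\Oo$. Hence
$\langle\Gamma_\Oo,\rho\rangle=M_\Oo(q)>0$, which is (i).

\pa{5.7} {\bf Remark.} The proof shows that $\Oo_\rho$ is the wave front set of
a character with the same parameters in large characteristic. So it is computed
by Lusztig's rule (\cite{Lu5}), using the Springer correspondence in
characteristic zero.

\end{document}
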